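\documentclass[11pt,reqno]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{step}{Step}
\numberwithin{equation}{section}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CPb}{\overline{\mathbb{CP}^2}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ucp}{u_{\CP^2}}
\newcommand{\hm}{\widehat{\mu}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Ribbon knots in definite $4$-manifolds]{Ribbon knots in definite $4$-manifolds and the Bogomolov--Miyaoka--Yau inequality}
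\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a smooth sphere in a closed definite $4$-manifold with $b_2=m$ has self-intersection at most $5m$ in absolute value, provided that its exterior can be built without $3$-handles. As a consequence, for every $m$ there is a topologically slice knot which bounds no ribbon disk in punctured $\#^m\CP^2$, in any homology class. The proof uses a Morse function without critical points of index one to obtain compactness for a real form of the Kapustin--Witten equations. By the same method we prove the Bogomolov--Miyaoka--Yau inequality $c_1^2\leq 3c_2$ for every closed symplectic $4$-manifold which has a handle decomposition without $1$-handles.
\end{abstract}
\maketitle

\section{Introduction}

A knot is \emph{slice} in a closed $4$-manifold $M$ if it bounds a smooth disk in $M^\times:=M\smallsetminus\mathring B^4$. Every knot is slice in $S^2\times S^2$ and in $\CP^2\#\CPb$ \cite{Norman,Suzuki}, and every knot can be untied by two twists \cite{Ohyama}. Definite manifolds are more restrictive, and slicing knots in them is a proposed route to exotic smooth structures; see \cite{Manolescu} for a survey. Kjuchukova, Miller, Ray, and Sakall{\i} \cite{KMRS} studied the least $m$ for which $K$ bounds a null-homologous disk in $(\#^m\CP^2)^\times$, denoted $\ucp(K)$, and bounded it from below using lattice embeddings.

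Much less is known when the homology class of the disk is unrestricted. Some knots are not slice in $\CP^2$ \cite{Yasuhara}, but every knot is topologically slice in $\CP^2\#\CP^2$ \cite{KPRT}, and to our knowledge no knot has been shown not to be slice, or even ribbon, in that manifold. The difficulty is to exclude disks of very large self-intersection. For spheres in $\#^m\CP^2$ there are bounds in divisible classes \cite{Rokhlin,HS} and, by \cite{Furuta}, in characteristic classes. All other classes contain locally flat spheres \cite{LW}. Ballinger \cite{Ballinger} found a smooth sphere of square $20$ in $\#^4\CP^2$ and conjectured that this is the largest possible value.

We give a bound which holds in every homology class. Call a disk in $M^\times$, or a sphere in $M$, \emph{handle-ribbon} if its exterior has a handle decomposition with handles of index at most two. For example, a knot obtained from a ribbon knot by $m$ successive $(+1)$-twists, each on any number of strands, bounds a handle-ribbon disk in $(\#^m\CP^2)^\times$ (Section~\ref{sec:twisting}).

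\begin{theorem}\label{thm:sphere}
Let $M$ be a closed definite $4$-manifold with $b_2(M)=m$, and let $S\subseteq M$ be a handle-ribbon sphere. Write $[S]=(a_1,\dots,a_m)$ in a basis which diagonalizes the intersection form. Then
\[
\sum_{i=1}^m\Big\lfloor\frac{a_i^2}{4}\Big\rfloor\leq m .
\]
In particular, $|S\cdot S|\leq 5m$.
\end{theorem}

The displayed inequality is attained for every $m$ (Example~\ref{ex:sharp}). For $m=4$ the theorem proves Ballinger's conjecture for handle-ribbon spheres. It has the following consequence for knots.

\begin{theorem}\label{thm:knots}
For every $m$ there is a topologically slice knot which bounds no handle-ribbon disk, in any homology class, in $(\#^m\CP^2)^\times$. In particular, this knot cannot be obtained from a ribbon knot by $m$ successive $(+1)$-twists.
\end{theorem}

The knots are cables of a Whitehead double, and the conclusion holds in every simply connected positive definite manifold with $b_2=m$. Theorem~\ref{thm:sphere} also applies to null-homologous disks, through the double branched cover. Let $\ucp^{\mathrm{r}}(K)$ be defined as $\ucp(K)$, but using handle-ribbon disks. Let $K_a$ be the twist knot of determinant $4a+1$, with the conventions of \cite[Section~4]{KMRS}.

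\begin{theorem}\label{thm:twist}
For $a\geq 3$ we have $(a-4)/5\leq \ucp^{\mathrm{r}}(K_a)\leq a-2$.
\end{theorem}

By contrast, the topological $\CP^2$-slicing number of $K_a$ is at most four \cite[Proposition~1.5]{KMRS}.

\subsection{Symplectic $4$-manifolds}
For complex curves, bounds of the shape of Theorem~\ref{thm:sphere} come from the logarithmic form of the Bogomolov--Miyaoka--Yau inequality $c_1^2\leq 3c_2$ \cite{Miyaoka,Yau}. It is a long-standing question whether that inequality holds for symplectic $4$-manifolds, apart from irrational ruled surfaces and their blow-ups; see \cite[Chapter~10]{GS}, and \cite{FL} for a program to prove it using non-abelian monopoles. The proof of Theorem~\ref{thm:sphere} uses a line bundle. Using a bundle of rank two instead, we obtain the following.

\begin{theorem}\label{thm:bmy}
Let $X$ be a closed symplectic $4$-manifold which has a handle decomposition without $1$-handles. Then $c_1(X)^2\leq 3c_2(X)$, or equivalently $3\sigma(X)\leq\chi(X)$. Equality holds only if $b_2(X)=1$.
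\end{theorem}

The handle decomposition need not be related to the symplectic form. Thus a simply connected symplectic counterexample to the inequality would also be a closed simply connected $4$-manifold which requires $1$-handles, as sought in \cite[Problem~4.18]{Kirby}.

\subsection{Connection with other invariants}
Two observations explain why the familiar invariants do not give Theorem~\ref{thm:sphere}. First, any class $(a_1,\dots,a_m,0,\dots,0)$ contains a handle-ribbon sphere once there are enough zeros (Example~\ref{ex:sharp}). So an obstruction which is unaffected by blowing up a negative definite manifold, such as a lattice embedding or a correction term, cannot suffice. Second, a primitive non-characteristic class contains a sphere after a bounded number of stabilizations by $S^2\times S^2$ \cite{Wall}. So an obstruction which tolerates a few stabilizations, such as a signature, cannot suffice either.

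We use equations in which the two halves of the intersection form play different roles. For a unitary connection $A$ on a bundle $E$ and an $E$-valued $1$-form $\psi$, they are
\begin{equation}\label{eq:intro}
F_A^+=\hm(\psi)^+,\qquad d_A^-\psi=0,\qquad d_A^*(e^{-f}\psi)=0,
\end{equation}
where $\hm$ is quadratic and $f$ is a function. For $f=0$ these are the Kapustin--Witten equations \cite{KW}, at an endpoint of their family, for the real form $PU(N,1)$. On K\"ahler surfaces they are the equations with which Simpson \cite{Simpson} reproved the Bogomolov--Miyaoka--Yau inequality. In general their solution spaces fail to be compact, and Taubes \cite{TaubesSL} showed that the failure is governed by $\Z/2$ harmonic $1$-forms. Our main observation is that $\psi$ is bounded a priori if $f$ is a large multiple of a Morse function with no critical points of index one. The estimate is a form of Witten's deformation \cite{Witten}.

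The rest of the argument adapts known ideas. For Theorem~\ref{thm:sphere} we collapse the sphere to an orbifold point, following Fintushel and Stern \cite{FS}, and apply the Borsuk--Ulam theorem, in the spirit of Furuta \cite{Furuta}. For Theorem~\ref{thm:bmy} we perturb by a large multiple of the symplectic form, following Taubes \cite{TaubesSW}.

\subsection{Some open questions}
We have not been able to remove the hypotheses on handles. In particular, we do not obtain a knot which is not \emph{slice} in $\#^m\CP^2$. Note that if $\ucp(K)\leq m$, then $K$ is concordant to a knot with $\ucp^{\mathrm r}\leq m$ \cite[Theorem~5.7]{CT}.

\begin{problem}
Does Theorem~\ref{thm:sphere} hold for all smooth spheres?
\end{problem}

If so, the proofs in Section~\ref{sec:knots} would give knots which are not slice in $\#^m\CP^2$, and would show that $\ucp(K_a)$ grows linearly.

\begin{problem}
Does Theorem~\ref{thm:bmy} hold for all simply connected symplectic $4$-manifolds?
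\end{problem}

\subsection*{Outline}
Section~\ref{sec:background} collects facts about twisting and about bundle-valued $1$-forms. Section~\ref{sec:estimates} contains the a priori estimates. We prove Theorem~\ref{thm:sphere} in Section~\ref{sec:sphere}, Theorems~\ref{thm:knots} and~\ref{thm:twist} in Section~\ref{sec:knots}, and Theorem~\ref{thm:bmy} in Section~\ref{sec:bmy}.

\subsection*{Conventions}
Manifolds are smooth, connected, and oriented, and embeddings are smooth. We write $\|\cdot\|$ for the $L^2$ norm. Positive constants $c$ and $C$ may change from line to line, and never depend on the connection or the $1$-form under discussion.

\section{Background and elementary observations}\label{sec:background}

\subsection{Twisting}\label{sec:twisting}
A \emph{$(\pm1)$-twist} on a knot $K$ is a $\pm1$ surgery on an unknot $\gamma\subseteq S^3\smallsetminus K$. It is undone by a twist of the opposite sign. A $(+1)$-twist with linking number zero adds a generalized positive crossing in the sense of \cite{CT,KMRS}. In particular, a positive to negative crossing change is a $(-1)$-twist with linking number zero.

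Suppose that $K$ bounds a disk $\Delta\subseteq M^\times$, and attach a $(\pm1)$-framed $2$-handle along $\gamma$. Then $\Delta$ becomes a disk for the twisted knot in $(M\#\CP^2)^\times$ or $(M\#\CPb)^\times$, respectively. Its class gains a coordinate equal, up to sign, to the linking number, and its exterior gains a $2$-handle. So twisting preserves the handle-ribbon property. Ribbon disks in $B^4$ have this property.

If $\partial\Delta$ is the unknot, then the union of $B^4$ with a neighborhood of $\Delta$ is a neighborhood of a sphere in $M$. This sphere has the same exterior and the same class as $\Delta$.

\begin{example}\label{ex:sharp}
A $(-1)$-twist with linking number $d$ turns the unknot $T_{d,-1}$ into the positive torus knot $T_{d,d-1}$, which can then be unknotted by positive to negative crossing changes. Repeating this, we see that $(a_1,\dots,a_m,0,\dots,0)$ contains a handle-ribbon sphere when there are enough zeros. Taking $d=2$ and $d=3$ gives handle-ribbon spheres in the classes $(2,\dots,2)$ and $(3,0)$, which attain equality in Theorem~\ref{thm:sphere}.
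\end{example}

\subsection{Bundle-valued $1$-forms}
Let $X$ be a closed Riemannian $4$-manifold, or a closed $4$-orbifold with one cone point. Let $E\to X$ be a Hermitian bundle of rank $N$. A \emph{pair} $(A,\psi)$ consists of a unitary connection on $E$ and an $E$-valued $1$-form, both of class $W^{1,6}$ and hence continuous. Put
\[
\mu=\mu(\psi):=-\psi\wedge\psi^*,\qquad \hm:=\mu+\tr\mu,\qquad R:=F_A-\hm .
\]
These are $2$-forms with values in $\mathfrak u(E)$, where scalars stand for multiples of the identity. On $\mathfrak u(E)$ we use the two positive definite forms
\[
\langle x,y\rangle:=-\tr(xy),\qquad B(x,y):=-\tr(xy)+\tfrac1{N+1}\tr x\tr y .
\]
They satisfy $B(x,\hm)=\langle x,\mu\rangle$. Norms of $R$ and $\hm$ will be taken with respect to $B$. For a smooth function $f$, put
\[
D_A\psi:=(d_A^*\psi,\sqrt2\,d_A^-\psi),\qquad D_A^f\psi:=(d_A^*\psi+\psi(\nabla f),\sqrt2\,d_A^-\psi).
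\]
These operators are elliptic and have the same index. When $X$ is a manifold, the index theorem gives
\begin{equation}\label{eq:index}
\ind_{\mathbb C}D_A=c_1(E)^2-2c_2(E)-N(1-b_1+b^-).
\end{equation}
Finally, let $\kappa(E):=4\pi^2\big(2c_2(E)-\frac N{N+1}c_1(E)^2\big)$.

\begin{lemma}\label{lem:identities}
Pointwise, $|\hm^+|=|\hm^-|$, and $\mu(\psi)=0$ if and only if $\psi=v\otimes e$ for a real covector $v$ and some $e\in E$. Moreover, every pair satisfies
\begin{gather}
\|d_A^+\psi\|^2-\|d_A^-\psi\|^2=\int_X\tr(F_A\wedge\mu),\label{eq:stokes}\\
\|R^-\|^2+2\|d_A^+\psi\|^2=\kappa(E)+\|R^+\|^2+2\|d_A^-\psi\|^2,\label{eq:energy}\\
\int_X e^{-f}\big(|d_A\psi|^2+|d_A^*\psi+\psi(\nabla f)|^2\big)
=\int_X e^{-f}\big(|\nabla_A\psi|^2+(\Ric+\Hess f)(\psi,\psi)+\langle F_A,\mu\rangle\big),\label{eq:bochner}\\
\tfrac12d^*d|\psi|^2+|\nabla_A\psi|^2+\Ric(\psi,\psi)+2\langle F_A^+,\mu\rangle=|D_A\psi|^2+d^*\Theta,\label{eq:weitz}
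\end{gather}
where $\Theta$ is a $1$-form with $|\Theta|\leq C|\psi||D_A\psi|$, and the last identity holds weakly.
\end{lemma}

\begin{proof}
Reordering $1$-forms gives $\tr(\mu\wedge\mu)=-\tr\mu\wedge\tr\mu$. So $B(\hm\wedge\hm)=0$, which is the first assertion. In an orthonormal frame, $\mu=0$ says that $\psi_a\psi_b^*=\psi_b\psi_a^*$ for all $a,b$, which means that the $\psi_a$ are real multiples of one vector.

By approximation, we may assume that the pair is smooth. Identity~\eqref{eq:stokes} follows by integrating
\[
d(\psi^*\wedge d_A\psi)=d_A\psi^*\wedge d_A\psi-\tr(F_A\wedge\mu).
\]
By Chern--Weil theory, $\int B(F_A\wedge F_A)=-\kappa(E)$. Hence $\int B(R\wedge R)=-\kappa(E)+2\int\tr(F_A\wedge\mu)$, which gives~\eqref{eq:energy}.

The Bochner formula for $d_A^*d_A+d_Ad_A^*$ has bundle curvature term $\sum_{a,b}\re\langle F_{ab}\psi_a,\psi_b\rangle=\langle F_A,\mu\rangle$. Replacing $d_A^*$ by the adjoint of $d_A$ for the weight $e^{-f}$ adds $\nabla_{\nabla f}+\Hess f$ to this operator, and~\eqref{eq:bochner} follows. Lastly, $D_A^*D_A=d_A^*d_A+d_Ad_A^*-d_A^*{*}d_A$. The operator $d_A^*{*}d_A$ is algebraic, and by~\eqref{eq:stokes} its quadratic form is $\langle F_A^--F_A^+,\mu\rangle$. Taking the pointwise inner product of $D_A^*D_A\psi$ with $\psi$ gives~\eqref{eq:weitz}.
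\end{proof}

\section{Estimates from a Morse function}\label{sec:estimates}

In this section we assume that $X$ has a Morse function $h$ with no critical points of index one. If there is a cone point, we require that near it the metric is flat and $h=|x|^2/2$ in an orbifold chart.

\begin{lemma}\label{lem:weight}
There is a smooth function $f$ such that, if $\lambda_f$ denotes the least eigenvalue of $\Ric+\Hess f$, then
\[
\int_Xe^{-f}\big(|\nabla z|^2+\lambda_fz^2\big)\geq\int_Xe^{-f}z^2
\]
for all real functions $z\in W^{1,2}(X)$.
\end{lemma}

\begin{proof}
After composing $h$ with a diffeomorphism supported near its smooth critical points, we may assume that $\Hess h$ has eigenvalues $\pm1$ at every critical point. Let $Y$ be the vector field which equals $\frac34x$ in normal coordinates near each critical point, cut off in small balls. Then $|Y|\leq\frac9{10}|\nabla h|$ everywhere, and $\dv Y=3$ at the critical points.

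Take $f=2th$ with $t>0$, and write $z=e^{th}u$. Integration by parts gives
\begin{align*}
\int e^{-f}|\nabla z|^2&=\int|\nabla u|^2+\big(t^2|\nabla h|^2-t\dv\nabla h\big)u^2,\\
0\leq\int|\nabla u+tuY|^2&=\int|\nabla u|^2+\big(t^2|Y|^2-t\dv Y\big)u^2 .
\end{align*}
Let $\lambda$ be the least eigenvalue of $\Hess h$. Subtracting, we see that the left side of the desired inequality is at least $\int Vu^2$, where
\[
V=t^2\big(|\nabla h|^2-|Y|^2\big)+t\big(\dv Y-\dv\nabla h+2\lambda\big)-C .
\]
The coefficient of $t^2$ is nonnegative, and it is positive away from the critical points. The coefficient of $t$ equals $1$ at a critical point of index zero, and $2j-3$ at one of index $j\geq1$. Since $j\neq1$, it is positive near every critical point. So $V\geq1$ for large $t$.
\end{proof}

Fix such an $f$ from now on. The next result is the key to both main theorems.

\begin{proposition}\label{prop:apriori}
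If $D_A^f\psi=0$, then $\|\psi\|^2+\|R\|^2\leq C\big(\kappa(E)+2\|R^+\|^2\big)$.
\end{proposition}

\begin{proof}
Pointwise, $\langle F_A,\mu\rangle=B(R+\hm,\hm)\geq-\frac14|R|^2$, and $|\nabla|\psi||\leq|\nabla_A\psi|$ by Kato's inequality. So~\eqref{eq:bochner} and Lemma~\ref{lem:weight}, applied to $z=|\psi|$, give
\[
\int e^{-f}|\psi|^2\leq\int e^{-f}\big(|d_A\psi|^2+\tfrac14|R|^2\big).
\]
Since $d_A^-\psi=0$, identity~\eqref{eq:energy} says that $\|R\|^2+2\|d_A\psi\|^2=\kappa(E)+2\|R^+\|^2$.
\end{proof}

\begin{lemma}\label{lem:sup}
Suppose that $|D_A\psi|\leq C_0(1+|\psi|)$ and $\langle F_A^+,\mu\rangle\geq-C_0(1+|\psi|^2)$ pointwise. Then $\sup|\psi|\leq C(1+\|\psi\|)$, where $C$ depends only on $X$ and $C_0$.
\end{lemma}

\begin{proof}
By~\eqref{eq:weitz}, $(1+d^*d)|\psi|^2\leq g_0+d^*g_1$ with $|g_0|,|g_1|\leq C(1+|\psi|^2)$. The inverse of $1+d^*d$ preserves positivity and is bounded from $W^{-1,5}$ to $W^{1,5}\subseteq C^0$. Therefore
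\[
\sup|\psi|^2\leq C\big(1+\||\psi|^2\|_{L^5}\big)\leq C\big(1+\|\psi\|^{2/5}\sup|\psi|^{8/5}\big),
\]
and the result follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:sphere}}\label{sec:sphere}

We first prove an inequality for orbifolds, and then compute the index which appears in it.

\begin{proposition}\label{prop:orbifold}
Let $Z$ be a compact negative definite $4$-manifold, built from handles of index at most two, whose boundary is a spherical space form. Let $X$ be the orbifold obtained by coning off $\partial Z$. Then $\ind_{\mathbb C}D_A\leq0$ for every orbifold line bundle $L\to X$.
\end{proposition}

\begin{proof}
Turning the handle decomposition upside down gives a Morse function on $X$ whose minimum is the cone point and whose other critical points have index at least two. So Section~\ref{sec:estimates} applies.

Since $b^+(X)=0$, the operator $d^+$ from $1$-forms to self-dual $2$-forms is surjective, and it has a bounded right inverse $L^6\to W^{1,6}$. Hence $L$ has a connection $A_0$ with $F_{A_0}^+=0$. Let $a(\psi)$ be the image of $\hm(\psi)^+$ under the right inverse, and put $A(\psi):=A_0+a(\psi)$. The pair $(A(\psi),\psi)$ has $R^+=0$. Consider
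\[
\Phi\colon W^{1,6}(\Lambda^1\otimes L)\longrightarrow L^6\big((\Lambda^0\oplus\Lambda^-)\otimes L\big),\qquad\Phi(\psi):=D^f_{A(\psi)}\psi .
\]

The zero set of $\Phi$ is bounded. Indeed, if $\Phi(\psi)=0$, then Proposition~\ref{prop:apriori} bounds $\|\psi\|$. Since $\langle F_A^+,\mu\rangle=|\hm^+|^2\geq0$, Lemma~\ref{lem:sup} then bounds $\sup|\psi|$. So $a(\psi)$ is bounded in $W^{1,6}$, and the elliptic estimate for $D_{A_0}$ bounds $\psi$ in $W^{1,6}$.

Now suppose that the index is positive. The map $\Phi-D^f_{A_0}$ is odd, continuous, and compact. After moving an operator of finite rank from one term to the other, we can write $\Phi=D'+K$, where $K$ is still odd and compact, and $D'$ is linear and surjective with nonzero finite-dimensional kernel. Let $Q$ be a right inverse of $D'$. Then $Q\Phi$ is an odd compact perturbation of the identity, and its image lies in a proper closed subspace. By the Borsuk--Ulam theorem for such maps \cite[Chapter~2]{Deimling}, it has a zero on every sphere centered at the origin. Since $Q$ is injective, this contradicts the previous paragraph.
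\end{proof}

Let $S\subseteq M$ be a sphere of square $-k<0$. Replacing a neighborhood of $S$ by the cone $\mathbb C^2/(\Z/k)$ gives an orbifold $\widehat M$. A line bundle $L\to M$ determines an orbifold line bundle $\widehat L\to\widehat M$ which agrees with it on the exterior of $S$. Write $\ind(L)$ and $\ind(\widehat L)$ for the complex indices of $D_A$ on these bundles.

\begin{lemma}\label{lem:index}
If $\ell:=\langle c_1(L),[S]\rangle$ satisfies $0<\ell<k$, then $\ind(\widehat L)=\ind(L)+\ell+1$.
\end{lemma}

\begin{proof}
By excision, the difference of the indices depends only on $k$ and $\ell$. So we may take $M$ to be the Hirzebruch surface with negative section $S$, and $c_1(L)$ to be $\ell$ times the class of a fiber. Then $\ind(L)=-2$ by~\eqref{eq:index}. The orbifold $\widehat M$ is the weighted projective plane $\mathbb P(1,1,k)$, and $\widehat L=\mathcal O(\ell)$.

On a K\"ahler surface, the symbol of $D_A$ is isomorphic to that of $\bar\partial^*+\bar\partial\colon\Omega^{1,2}\oplus\Omega^{1,0}\to\Omega^{1,1}$. So $\ind(\widehat L)=\chi(\Omega^1(\ell))$. The weighted Euler sequence
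\[
0\to\Omega^1\to\mathcal O(-1)^{\oplus2}\oplus\mathcal O(-k)\to\mathcal O\to0
\]
gives
\[
\chi(\Omega^1(\ell))=2\chi(\mathcal O(\ell-1))+\chi(\mathcal O(\ell-k))-\chi(\mathcal O(\ell))=2\ell+0-(\ell+1)=\ell-1 .
\]
Here we used that $\mathcal O(j)$ has no higher cohomology for $j>-k-2$, and counted monomials.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sphere}]
Orient $M$ to be negative definite. It is obtained from a neighborhood of $S$ by attaching handles of index at least two, so it is simply connected. A diagonalizing basis $e_1,\dots,e_m$ exists by Donaldson's theorem \cite{Donaldson}. We may assume that all $a_i\geq0$, and that some $a_i\geq2$, since otherwise the sum vanishes. Put $k:=\sum a_i^2$.

Let $L$ be the line bundle with $\langle c_1(L),e_i\rangle=n_i:=\lfloor a_i/2\rfloor$. Then $\ell=\sum n_ia_i$ lies strictly between $0$ and $k$. The exterior of $S$ satisfies the hypotheses of Proposition~\ref{prop:orbifold}. Together with Lemma~\ref{lem:index} and~\eqref{eq:index}, this gives
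\[
0\geq\ind(\widehat L)=\Big(-\sum n_i^2-1-m\Big)+\sum n_ia_i+1=\sum\Big\lfloor\frac{a_i^2}{4}\Big\rfloor-m .
\]
Since $a_i^2\leq4\lfloor a_i^2/4\rfloor+1$, it follows that $k\leq5m$.
\end{proof}

\section{Cables and twist knots}\label{sec:knots}

\begin{proof}[Proof of Theorem~\ref{thm:knots}]
Let $J$ be the positively clasped untwisted Whitehead double of the right-handed trefoil, and let $J_p$ be its $(p,1)$-cable. The Alexander polynomial of $J_p$ is one, so $J_p$ is topologically slice \cite[Theorem~11.7B]{FQ}. Since $\tau(J)=1$ \cite{HeddenWh}, we have $\tau(J_p)\geq p$ \cite[Theorem~1.2]{HeddenCable}. A $(-1)$-twist with linking number zero at the clasp unknots $J$. This twist preserves the Seifert framing, so it also unknots $J_p$.

Suppose that $J_p$ bounds a handle-ribbon disk in $M^\times$ with class $(a_1,\dots,a_m)$, where $M$ is simply connected and negative definite. By \cite[Theorem~1.1]{OS},
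\[
2\tau(J_p)\leq\sum\big(a_i^2-|a_i|\big).
\]
By Section~\ref{sec:twisting}, the class $(a_1,\dots,a_m,0)$ in $M\#\CPb$ contains a handle-ribbon sphere. Since $a_i^2-|a_i|\leq4\lfloor a_i^2/4\rfloor$, Theorem~\ref{thm:sphere} gives $2p\leq4(m+1)$. Reversing orientations, we see that the mirror image of $J_{2m+3}$ has the required properties.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:twist}]
We use three facts from \cite[Section~4]{KMRS}. The knot $K_a$ becomes the ribbon knot $K_2$ after $a-2$ positive to negative crossing changes. Its signature is zero. Its double branched cover $\Sigma_2(K_a)=L(4a+1,2)$ bounds the negative definite linear plumbing $U$ with weights $-(2a+1)$ and $-2$. The first fact gives the upper bound.

Let $\Delta\subseteq(\#^m\CP^2)^\times$ be a null-homologous handle-ribbon disk for $K_a$, and let $W$ be the double cover branched along $\Delta$. Then $b_2(W)=2m$ and $\sigma(W)=2m+\sigma(K_a)$, so $W$ is positive definite; see the proofs of \cite[Theorem~3.7]{CL} and \cite[Theorem~1.1]{KMRS}. Moreover, $W$ is obtained from the double cover of the exterior of $\Delta$ by attaching one $2$-handle. So $W$ is built from handles of index at most two.

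The closed manifold $U\cup-W$ is negative definite with $b_2=2m+2$. It is obtained from a neighborhood of the sphere of square $-(2a+1)$ by attaching the remaining $2$-handle of $U$ and then the dual handles of $W$. All of these have index at least two, so this sphere is handle-ribbon. Theorem~\ref{thm:sphere} gives $2a+1\leq10m+10$, that is, $a\leq5m+4$.
\end{proof}

\section{Proof of Theorem~\ref{thm:bmy}}\label{sec:bmy}

Let $(X,\omega)$ be a closed symplectic $4$-manifold without $1$-handles, so that $X$ is simply connected. If $b^+=1$, then $c_1^2=9-b^-$ and $3c_2=9+3b^-$, and the theorem holds. So assume that $b^+\geq2$, and suppose for a contradiction that $3c_2(X)\leq c_1(X)^2$.

Fix a compatible almost complex structure $J$ and the associated metric, and take $f$ from Lemma~\ref{lem:weight}. For $k\geq0$, let $E_k$ be the Hermitian bundle of rank two with $c_1(E_k)=c_1(X)$ and $c_2(E_k)=c_2(X)-k$. Thus $E_0=TX$, and $\kappa(E_k)\leq0$ for all $k$. We will join an equation with exactly one solution to a small perturbation of~\eqref{eq:intro}, which has none.

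\subsection{An equation with one solution}
Write $\psi=\alpha+\beta$ with $\alpha$ of type $(1,0)$ and $\beta$ of type $(0,1)$, and regard $\alpha$ as a complex linear map $TX\to E_k$. In a unitary coframe $\theta^1,\theta^2$, both are $2\times2$ matrices, with columns $\alpha_j$ and $\beta_j$. The component of $\mu$ along $\omega$ is $\frac i2(\alpha\alpha^*-\beta\beta^*)\omega$, and its $(2,0)$ part is $-\alpha\tilde\beta^*\theta^1\wedge\theta^2$, where $\tilde\beta:=(\beta_2,-\beta_1)$.

For $r\geq1$ put
\[
\zeta(\psi):=\mu(\psi)^+-\tfrac{ir}2\omega ,
\]
and let $\delta(\psi)$ be the pointwise distance from $\psi$ to the set $\{\alpha\alpha^*=r,\ \beta=0\}$. In each fiber this set is a single $U(2)$-orbit. If $|\zeta|/r$ is small, then $\alpha\alpha^*\geq r/2$. The $(2,0)$ part then bounds $\beta$, and the component along $\omega$ bounds $\alpha\alpha^*-r$. Therefore
\begin{equation}\label{eq:zeta}
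|\zeta|\geq c\min(r,\sqrt r\,\delta),\qquad\text{and hence}\qquad(1+|\psi|^2/r)\,|\zeta|^2\geq cr\delta^2 .
\end{equation}

Let $A_T:=\nabla-\frac12J(\nabla J)$ be the canonical unitary connection on $TX$, with curvature $F_T$, and let $\iota\in\Omega^{1,0}(TX)$ be the identity. The form $d_{A_T}\iota$ is the torsion of $A_T$, which has type $(0,2)$ since $d\omega=0$, and so is self-dual. Also $d_{A_T}^*\iota=0$ since $d^*\omega=0$. Thus $D_{A_T}\iota=0$. Define
\[
e(\psi):=\frac{3\,\alpha F_T^+\alpha^*}{r+|\psi|^2},\qquad\nu(\psi):=(1+|\psi|^2/r)\,\zeta(\psi)+e(\psi).
\]
Note that $e$ is bounded independently of $r$. The pair $(A_T,\sqrt r\,\iota)$ solves
\begin{equation}\label{eq:model}
D_A\psi=0,\qquad F_A^+=\nu(\psi).
\end{equation}
Until $r$ is fixed in Section~\ref{sec:path}, constants are independent of $r$ and $k$.

\begin{proposition}\label{prop:model}
For large $r$, the pair $(A_T,\sqrt r\,\iota)$ is, up to isomorphism, the only solution of~\eqref{eq:model} on any of the bundles $E_k$. Every solution of the linearized equations at this pair is an infinitesimal gauge transformation.
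\end{proposition}

\begin{proof}
The number $\int\langle F_A^+,i\omega\rangle$ depends only on $c_1$. So integrating~\eqref{eq:weitz} gives, for every pair,
\begin{equation}\label{eq:taubes}
\|D_A\psi\|^2=\int|\nabla_A\psi|^2+\Ric(\psi,\psi)+2\langle F_A^+,\zeta\rangle+r\langle F_T,i\omega\rangle .
\end{equation}
Let $\nabla'$ be the connection on $\Lambda^1\otimes E_k$ induced by $A_T$ and $A$. It preserves types, and it differs from $\nabla_A$ by a fixed tensor which exchanges the two types. Expand $|\nabla_A\psi|^2$ accordingly, and integrate by parts the cross term containing $\nabla'\beta$. This gives
\begin{equation}\label{eq:taubes2}
\|D_A\psi\|^2=\int|\nabla'\psi|^2+n(\beta,\nabla'\alpha)+q(\psi)+2\langle F_A^+,\zeta\rangle+r\langle F_T,i\omega\rangle ,
\end{equation}
where $n$ is bilinear and $q$ is quadratic, and both are $U(2)$-invariant and depend only on $(X,\omega,J)$. Consider the invariant function
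\[
G(\psi):=q(\psi)+2\langle e(\psi),\zeta(\psi)\rangle+r\langle F_T,i\omega\rangle
\]
on the fibers of $\Lambda^1\otimes E_k$. On the orbit $\{\delta=0\}$ it equals $rg$, for a function $g$ on $X$.

Evaluating~\eqref{eq:taubes2} at $(A_T,\sqrt r\,\iota)$, where $\beta$, $\zeta$, and $\nabla'\psi$ vanish, shows that $\int g=0$. Next take the first variation of~\eqref{eq:taubes2} in $\psi$ at the same pair. Since $e=F_T^+$ there, we find that the fiberwise derivative of $G$ vanishes on $\{\delta=0\}$. Now $G/r$ is a fixed smooth function of $\psi/\sqrt r$ with at most quadratic growth. So $|G-rg|\leq C\delta^2$.

Using this bound, the inequality $|\beta|\leq\delta$, and~\eqref{eq:zeta}, we obtain
\begin{equation}\label{eq:coercive}
\|D_A\psi\|^2-2\int\langle F_A^+-\nu(\psi),\zeta\rangle\geq\tfrac12\|\nabla'\psi\|^2+(cr-C)\|\delta\|^2
\end{equation}
for every pair. Take $r>C/c$. A solution of~\eqref{eq:model} then has $\delta=0$ and $\nabla'\psi=0$. So $\psi/\sqrt r$ is a parallel unitary isomorphism $TX\to E_k$, which proves the first statement.

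If $(a,\phi)$ solves the linearized equations, then the left side of~\eqref{eq:coercive} at $(A_T+ta,\sqrt r\,\iota+t\phi)$ is $O(t^3)$. So $\phi$ is tangent to $\{\delta=0\}$, and $\nabla'\phi+\sqrt r\,a\otimes\iota=0$. That is, $\phi=\sqrt r\,x\iota$ for a section $x$ of $\mathfrak u(TX)$, and $a=-d_{A_T}x$.
\end{proof}

\subsection{A path of equations}\label{sec:path}
Proposition~\ref{prop:apriori} alone does not control solutions well enough when $r$ is large. We also need the following statement, which amounts to the absence of weighted $\Z/2$ harmonic $1$-forms.

\begin{lemma}\label{lem:limit}
There is no sequence of pairs $(A_j,\psi_j)$, on bundles of rank two, such that $D^f_{A_j}\psi_j=0$, $\|\psi_j\|=1$, $\|\nabla_{A_j}\psi_j\|$ is bounded, and $\mu(\psi_j)^+\to0$ in $L^2$.
\end{lemma}

\begin{proof}
Suppose that there is one. Then $|\psi_j|$ is bounded in $L^4$ by the Kato and Sobolev inequalities, and $\mu(\psi_j)\to0$ by Lemma~\ref{lem:identities}.

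\begin{step}The limit.\end{step}
Let $P_j$ be the symmetric tensor with components $P_{ab}=\re\langle\psi_a,\psi_b\rangle$, where $\psi=\psi_j$. Put $Q_j:=P_j/|\psi_j|$, extended by zero where $\psi_j=0$. This is an invariant Lipschitz function of $\psi_j$, so $Q_j$ is bounded in $W^{1,2}$. Pass to a subsequence so that $Q_j\to Q$ weakly in $W^{1,2}$, strongly in $L^2$, and almost everywhere, and so that $\mu(\psi_j)\to0$ almost everywhere.

By Lemma~\ref{lem:identities}, $Q$ takes values in the cone $\mathcal C$ of nonnegative symmetric tensors of rank at most one. Write $Q=v\otimes v/|v|$, where $v$ is a real $1$-form defined up to sign. Then $\|v\|=1$ and $P_j\to v\otimes v$. Where $v\neq0$, the chain rule defines $\nabla v$ almost everywhere, up to the same sign, and $|\nabla v|$ is comparable to $|\nabla Q|$. Put $\nabla v=0$ where $v=0$.

\begin{step}The limit satisfies $D^fv=0$ almost everywhere.\end{step}
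The tensors $\re\langle\nabla_a\psi_b,\psi_c\rangle$ are bounded in $L^{4/3}$. Let $H_{abc}$ be a weak limit. The sections $\psi_c-\sum_dP_{cd}\psi_d/|\psi|^2$ vanish when $\mu(\psi)=0$ and are bounded by $C|\psi|$. So they tend to zero almost everywhere, and hence in $L^2$. Pairing them with $\nabla_a\psi_b$ and passing to the limit, we find that $H_{abc}=t_{ab}v_c$ for some tensor $t$ on the set where $v\neq0$.

We also have $H_{abc}+H_{acb}=\nabla_a(v_bv_c)$, and this forces $t=\nabla v$. The equations $\re\langle D^f_{A_j}\psi,\psi_c\rangle=0$ are linear in $\re\langle\nabla_a\psi_b,\psi_c\rangle$ and $P_j$, with fixed coefficients. In the limit they give $(D^fv)\,v_c=0$ for all $c$.

\begin{step}The limit is zero.\end{step}
There are Lipschitz tensors $Q^\epsilon$ which agree with $Q$ outside sets $\Omega_\epsilon$, such that the measure of $\Omega_\epsilon$ and the $W^{1,2}$ norm of $Q^\epsilon$ over $\Omega_\epsilon$ tend to zero \cite[Section~6.6]{EG}. We may assume that they take values in $\mathcal C$. Indeed, if $\lambda_2$ is the second largest eigenvalue of a symmetric tensor $Q'$, then taking the positive part of $Q'-\max(\lambda_2,0)$ is a Lipschitz retraction onto $\mathcal C$. The corresponding Lipschitz forms $v^\epsilon$ satisfy $\|v^\epsilon\|\to1$ and $\|D^fv^\epsilon\|\to0$.

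On the open set where it is nonzero, $v^\epsilon$ is a $1$-form with values in a flat real line bundle. It is the $W^{1,2}$ limit, as $\eta\to0$, of the compactly supported forms $(|v^\epsilon|-\eta)_+v^\epsilon/|v^\epsilon|$. So~\eqref{eq:stokes} and~\eqref{eq:bochner} hold for $v^\epsilon$, with $F_A=0$. With Lemma~\ref{lem:weight} they give $\|v^\epsilon\|\leq C\|D^fv^\epsilon\|$, a contradiction.
\end{proof}

For $s\in[0,1]$, consider the equations
\begin{equation}\label{eq:first}
D_A^{sf}\psi=0,\qquad F_A^+=(1-s)\nu(\psi)+s(\zeta+\tr\zeta),
\end{equation}
and put $\rho:=(3r\vol X)^{1/2}$.

\begin{lemma}\label{lem:gap}
For large $r$, the following hold on every $E_k$. Any solution of~\eqref{eq:first} with $\|\psi\|\leq\rho$ has $\|\psi\|<\rho$, and its component $\alpha$ is invertible somewhere. If $s=1$, then every solution has $\|\psi\|<\rho$.
\end{lemma}

\begin{proof}
A solution satisfies $|D_A\psi|\leq C|\psi|$ and $2\langle F_A^+,\zeta\rangle\geq|\zeta|^2-C$. So~\eqref{eq:taubes} gives
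\begin{equation}\label{eq:rough}
\|\nabla_A\psi\|^2+\|\zeta\|^2\leq C(r+\|\psi\|^2).
\end{equation}
Consider a sequence of solutions with $r\to\infty$.

Suppose that $\|\psi\|^2/r$ is bounded. Then $|\psi|/\sqrt r$ is bounded in $L^4$, and $\zeta/r\to0$ in $L^2$. By~\eqref{eq:zeta}, $\delta/\sqrt r\to0$ in measure. It follows that $\alpha$ is eventually invertible somewhere, and that $\|\psi\|^2/r\to2\vol X$.

Suppose instead that $s=1$ and $\|\psi\|^2/r\to\infty$. Since $\mu^+=\zeta+\frac{ir}2\omega$, the bound~\eqref{eq:rough} shows that the pairs $(A,\psi/\|\psi\|)$ contradict Lemma~\ref{lem:limit}. Together these two cases prove the lemma.
\end{proof}

At $s=1$, equations~\eqref{eq:first} are the case $\xi=\xi_0:=-\frac32r\omega$ of
\begin{equation}\label{eq:second}
D_A^f\psi=0,\qquad F_A^+=\hm(\psi)^++i\xi ,
\end{equation}
where $\xi$ lies in the space $\mathcal H^+$ of real harmonic self-dual forms. By Proposition~\ref{prop:apriori}, a solution of~\eqref{eq:second} on any $E_k$ satisfies
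\begin{equation}\label{eq:xi}
\|\psi\|+\|R\|\leq C\|\xi\|.
\end{equation}

There are no solutions when $\xi$ is small. Indeed, integrating~\eqref{eq:weitz} gives $\|\hm^+\|^2\leq C\|\psi\|^2+\|R^+\|\|\hm^+\|$. So $\|\hm\|\leq C\|\xi\|$, and therefore $\|F_A\|\leq C\|\xi\|$. For small $\xi$, Chern--Weil theory then forces $c_1(X)^2=0$. This is impossible, since $c_1(X)^2\geq3c_2(X)>0$.

Call a pair \emph{reducible} if $\psi$ takes values in a proper parallel subbundle. The gauge group acts freely on the remaining pairs. A solution of~\eqref{eq:second} with $\psi=0$ has $\tr F_A^+=2i\xi$. If instead $E_k=L_1\oplus L_2$ is a parallel splitting and $\psi$ takes values in $L_1$, then $\hm$ is diagonal and its first entry is twice its second. So $(2F_{L_2}-F_{L_1})^+=i\xi$. In both cases $\xi/\pi$ is the projection to $\mathcal H^+$ of an integral class. Thus reducible solutions occur for only countably many $\xi$.

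Fix a large $r$ for which $\xi_0$ is not one of these values. Since $\dim\mathcal H^+\geq2$, there is a segment in $\mathcal H^+$ which avoids all of them and joins $\xi_0$ to a point $\xi_1$ so small that~\eqref{eq:second} has no solutions.

Now form a smooth path of equations, parametrized by $t\in[0,1]$, by following~\eqref{eq:first}, pausing, and then following~\eqref{eq:second} along this segment. Let $\rho_t$ equal $\rho$ on the first part, increase continuously during the pause, and exceed the bound~\eqref{eq:xi} on the last part. On every $E_k$, the solutions with $\|\psi\|\leq\rho_t$ have the following properties.
\begin{enumerate}
\item[(a)] They are irreducible and satisfy $\|\psi\|<\rho_t$.
\item[(b)] At $t=0$ the only one is that of Proposition~\ref{prop:model}, and at $t=1$ there are none.
\end{enumerate}

\subsection{Counting solutions}
Modulo gauge, the linearized equations are, up to compact terms, the sum of $D_A$ and the anti-self-duality operator on $\mathfrak u(E_k)$. By~\eqref{eq:index}, their real index is
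\begin{equation}\label{eq:dim}
\big(2c_1^2-4c_2(E_k)-4(1+b^-)\big)+\big(8c_2(E_k)-2c_1^2-4(1+b^+)\big)=4\big(c_2(E_k)-\chi(X)\big)=-4k .
\end{equation}
So we expect a $1$-manifold of solutions on $E_0$, and no solutions on the other bundles. It remains to arrange this by a perturbation.

Let $G_A:=(1+\nabla_A^*\nabla_A)^{-1}$, acting on sections of $E_k$. By the maximum principle, $G_A$ does not increase the supremum norm. A \emph{word} is a section $w(A,\psi)$ obtained from the sections $\psi(V)$, for smooth vector fields $V$, by finitely many additions, multiplications by smooth complex functions, and applications of $G_A$. A \emph{perturbation} $\varpi$ adds finitely many terms $\gamma\otimes w$ to the equation for $\psi$, and finitely many terms $\gamma'\otimes iww^*$ to the curvature equation. Here $\gamma$ and $\gamma'$ are smooth real sections of $\Lambda^0\oplus\Lambda^-$ and $\Lambda^+$. Perturbations are smooth and gauge equivariant, have compact derivatives, and are defined on all the $E_k$ at once.

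\begin{claim}
At an irreducible pair, the values of the perturbations are dense in $L^6$.
\end{claim}

\begin{proof}[Proof of claim]
Let $\Pi$ be the orthogonal projection onto the $L^2$ closure of the space of words. This space is invariant under $G_A$ and under multiplication by functions. That family of operators is closed under adjoints, so $\Pi$ commutes with it. Hence $\Pi$ is a measurable bundle endomorphism which preserves $W^{2,2}$ and commutes with $\nabla_A^*\nabla_A$. It then commutes with $[\nabla_A^*\nabla_A,u]=d^*du-2\nabla_{\nabla u}$ for every function $u$, so it is parallel.

The image of $\Pi$ contains the values of $\psi$, so $\Pi=1$ by irreducibility. Thus the words span almost every fiber of $E_k$, and by polarization the $iww^*$ span almost every fiber of $\mathfrak u(E_k)$. The claim follows.
\end{proof}

Along our path, the inner product of $\mu$ with the right side of the curvature equation is at least $-C(1+|\psi|^2)$. So Lemma~\ref{lem:sup} gives a constant $\Lambda$ with the following property: if a pair has $\|\psi\|\leq\rho_t$ and solves the equations at time $t$ up to errors which are pointwise at most one, then $\sup|\psi|\leq\Lambda$.

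Define the \emph{size} of a perturbation to be the supremum of its pointwise norm over all pairs with $\sup|\psi|\leq\Lambda+1$. For $\varpi$ of size at most one, let $\mathcal M_k(\varpi)$ be the space of $(t,[A,\psi])$ which solve the perturbed equations on $E_k$ and satisfy $\|\psi\|\leq\rho_t$ and $\sup|\psi|\leq\Lambda+1$. The last inequality is then automatically strict. On these spaces $F_A^+$ is uniformly bounded. Since $\|F_A^-\|^2-\|F_A^+\|^2=4\pi^2(2c_2(E_k)-c_1^2)$, they are empty for all $k$ beyond a bound independent of $\varpi$.

We use Uhlenbeck's compactness and removal of singularities theorems in the following form \cite{U1,U2}; see also \cite[Section~4.4]{DK} and \cite[Section~3]{Kronheimer}. A sequence of connections on $E_k$ with $F^+$ uniformly bounded has a subsequence which, after bundle isomorphisms, converges weakly in $W^{1,6}_{\mathrm{loc}}$ off a finite set to a $W^{1,6}$ connection on some $E_{k'}$ with $k'\geq k$. If $k'=k$, then the finite set can be taken to be empty.

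For a sequence of solutions, the forms $\psi$ are uniformly bounded. By elliptic estimates, a subsequence of them converges locally uniformly off the finite set, and their $L^2$ norms converge. The words converge in the same sense. Indeed, if $w_j$ is uniformly bounded and converges to $w$, then $G_{A_j}w_j$ is uniformly bounded and has bounded energy. Any limit $y$ solves $(1+\nabla_A^*\nabla_A)y=w$ off the finite set, and hence everywhere, since points have zero capacity. In the same way, the limit pair solves the limiting equations on all of $X$. If $k'=k$, then the equations give strong convergence in $W^{1,6}$. All this remains true if the perturbations vary along the sequence, provided that they converge in a finite-dimensional space or that their sizes tend to zero.

A limit of reducible pairs is reducible, since a parallel subbundle extends over a finite set. So by (a) and (b), for every $\varpi$ of sufficiently small size, all points of all the $\mathcal M_k(\varpi)$ are irreducible and satisfy $\|\psi\|<\rho_t$, and none lies over $t=1$. As the size tends to zero, the points over $t=0$ must converge to the solution of Proposition~\ref{prop:model}. That solution lies on $E_0$, so the convergence is strong. Its linearization modulo gauge is injective and has index zero. By the implicit function theorem, for small $\varpi$ there is exactly one point over $t=0$, and it is regular.

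\begin{proof}[Completion of the proof of Theorem~\ref{thm:bmy}]
We choose a small $\varpi$ by downward induction on $k$. Suppose that $\mathcal M_{k'}(\varpi)$ is empty for all $k'>k$. Then $\mathcal M_k(\varpi)$ is compact. By the claim, there is a finite-dimensional space $\mathcal P$ of perturbations which surjects onto the cokernel of the linearization at each of its points, and so at all nearby pairs.

For $\varpi'\in\mathcal P$ near zero, the compactness statement above shows that $\mathcal M_{k'}(\varpi+\varpi')$ is still empty for $k'>k$, and that $\mathcal M_k(\varpi+\varpi')$ consists of such nearby pairs. By Sard's theorem, we can choose $\varpi'$ arbitrarily small so that the latter space is cut out transversely. By~\eqref{eq:dim} it has dimension $1-4k$. If $k\geq1$ it is therefore empty, and the induction continues with $\varpi+\varpi'$.

After finitely many steps we reach $k=0$. We then obtain a compact $1$-manifold whose boundary consists of its points over $t=0$ and $t=1$. There is exactly one such point, which is impossible. Hence $c_1(X)^2<3c_2(X)$ whenever $b^+\geq2$.
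\end{proof}

\end{document}
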